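\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\S}{\mathbb{S}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\na}{\nabla}
\newcommand{\pa}{\partial}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[Strongly inhomogeneous data in a generic container]{The Boltzmann equation with strongly inhomogeneous data in a generic container}
\author{Claude}
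\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the hard sphere Boltzmann equation in a bounded container with a specularly reflecting wall. In a generic $C^1$ container, every bounded and rapidly decreasing datum, however far from homogeneous, generates a unique global solution once the Knudsen number is large enough. This solution converges exponentially to a Maxwellian. The same holds in every Lipschitz container with ergodic billiard flow, in every polygonal prism, and, for data even in the velocity, in every cylinder. The proof rests on global bounds for the Boltzmann equation averaged along billiard orbits.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The problem}
A rarefied gas of hard spheres, enclosed in a container $\Om\subset\R^3$ whose wall acts as a mirror, is governed by
\begin{equation}\label{be}
\left\{\begin{aligned}
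&\pa_tF+v\cdot\na_xF=\eps Q(F,F),&& t>0,\ x\in\Om,\ v\in\R^3,\\
&F(0,x,v)=F_0(x,v),\\
&F(t,x,v)=F(t,x,v-2(v\cdot n)n),&& x\in\pa\Om.
\end{aligned}\right.
\end{equation}
The unknown $F\ge0$ is the particle density in phase space, $n=n(x)$ is the outer normal, and $1/\eps$ is the Knudsen number. We write $Q(f,g)=Q^+(f,g)-\nu[f]g$, where
\[
Q^+(f,g)(v)=\frac1{4\pi}\int_{\R^3\times\S^2}|v-u|f(u')g(v')\,du\,d\sigma,\qquad
\nu[f](v)=\int_{\R^3}|v-u|f(u)\,du,
\]
and $v',u'=\frac12(v+u)\pm\frac12|v-u|\sigma$.

Guo and Liu \cite{GL} solved \eqref{be} globally, in analytic strictly convex domains, for data close to a function of $|v|$. Their proof follows Arkeryd, Esposito and Pulvirenti \cite{AEP} and compares $F$ with Carleman's homogeneous solution \cite{Car}. Our aim is to treat data whose dependence on $x$ and on the direction of $v$ is arbitrary.

We do so for small $\eps$. Since $\eps F$ solves \eqref{be} with $\eps=1$, this is also the problem of data near vacuum. In the whole space it was solved by Illner and Shinbrot \cite{IS}, because the gas disperses before collisions accumulate. In a container nothing disperses. A small $\eps$ merely postpones the nonlinear evolution to times of order $1/\eps$, and on that time scale no small parameter multiplies $Q$.

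\subsection{Domain and characteristics}
A \emph{container} is a bounded connected open set with Lipschitz boundary. Put $\gamma_\pm=\{(x,v)\in\pa\Om\times\R^3:\pm v\cdot n>0\}$ and $d\gamma=|v\cdot n|\,dS\,dv$. By the area formula, almost every line meets $\pa\Om$ transversally in finitely many points, and $dx\,dv=d\gamma\,dt$ along chords. Following a chord and reflecting therefore defines, up to null sets, a bijection of $\gamma_-$ which preserves $d\gamma$ and $|v|$. By Poincar\'e recurrence, the flight times have an infinite sum almost everywhere. So the billiard flow $\Phi_t$ is defined for all $t$, almost everywhere on $\Om\times\R^3$, and preserves Lebesgue measure.

Set $S_tf=f\circ\Phi_{-t}$, and call $f$ \emph{invariant} if $S_tf=f$ for all $t$. Let $\Pi$ be the orthogonal projection of $L^2$ onto the invariant functions. It is a conditional expectation, so it preserves positivity and commutes with multiplication by functions of $|v|$. The container is \emph{ergodic} if $\Phi_t$ is ergodic on $\Om\times\S^2$, that is, if every invariant function depends only on $|v|$. A cube with a concentric ball removed is an example \cite{SC}.

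To speak of generic containers, fix a large ball $B$. Let $\D$ be the set of $\xi\in C^1(\overline B)$ such that $\xi>0$ on $\pa B$, $\na\xi\ne0$ on $\{\xi=0\}$, and $\Om=\{\xi<0\}$ is nonempty and connected. It is an open subset of a Banach space. We identify $\xi$ with its container.

\subsection{Main results}
Let $\jb v=(1+|v|^2)^{1/2}$, $w_l=\jb v^l$ and $\|f\|_{l,p}=\|w_lf\|_{L^p(\Om\times\R^3)}$. Let $\X$ be the space on which all the norms $\|\cdot\|_{l,p}$ with $l\ge0$ and $1\le p<\infty$ are finite. A \emph{solution} of \eqref{be} is a function $F\ge0$, locally bounded in time with values in $\X$, such that
\[
F(t)=S_tF_0+\eps\int_0^tS_{t-s}Q(F,F)(s)\,ds .
\]
Fix any bounded radial function $\Gamma(v)$ decaying faster than every power of $|v|$. We consider all data with
\begin{equation}\label{data}
0\le F_0(x,v)\le\Gamma(v),\qquad \int_{\Om\times\R^3}(1,|v|^2)F_0\,dx\,dv=|\Om|\,(1,3).
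\end{equation}
The second condition is a normalization, reached by rescaling $F$, $v$, $t$ and $\eps$. The corresponding Maxwellian is $\mu=(2\pi)^{-3/2}e^{-|v|^2/2}$.

\begin{theorem}\label{th1}
Consider one of the following cases.
\begin{itemize}
\item[(a)] $\Om$ is an ergodic container.
\item[(b)] $\Om=\omega\times(0,L)$, where $\omega$ is any polygon.
\item[(c)] $\Om=\omega\times(0,L)$, where $\omega\subset\R^2$ is any bounded Lipschitz domain, and the data satisfy $F_0(x,-v)=F_0(x,v)$.
\end{itemize}
There are positive constants $\eps_0$, $\lambda$ and $C_{l,p}$, depending on $\Om$ and $\Gamma$, with the following property. For $0<\eps\le\eps_0$ and every $F_0$ satisfying \eqref{data}, problem \eqref{be} has a unique global solution, and
\begin{equation}\label{decay}
\|F(t)-\mu\|_{l,p}\le C_{l,p}\,e^{-\lambda\eps t/p},\qquad t\ge0,\quad l\ge0,\quad 2\le p<\infty .
\end{equation}
\end{theorem}

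\begin{theorem}\label{th2}
The ergodic containers form a dense $G_\delta$ subset of $\D$. Hence, in a generic $C^1$ container, the conclusion of Theorem \ref{th1} holds for every $\Gamma$. For each fixed $\Gamma$, it holds on an open dense subset of $\D$.
\end{theorem}

Polynomials are dense in $C^1(\overline B)$, so the last statement also covers a $C^1$-open and $C^1$-dense set of analytic containers. In (b) and (c) nothing is assumed about the planar billiard. Case (c) includes a gas at rest with arbitrary positive continuous profiles of density and temperature.

The theorems have three limitations. The number $\eps_0$ comes from compactness and is not explicit. The solutions lie in every weighted $L^p$ with $p<\infty$, but we do not prove that they are bounded. Finally, some containers remain open, among them the ball and, for data that are not even, the circular cylinder.

We recall what is known. For general data, renormalized solutions exist by DiPerna--Lions \cite{DL} and Hamdache \cite{Ham}, but that theory does not provide uniqueness. Near a Maxwellian, \eqref{be} was solved by Guo \cite{Guo} in analytic strictly convex domains. Kim and Lee \cite{KL1,KL2} treated $C^3$ strictly convex domains and analytic cylinders, and Ko, Kim and Lee \cite{KKL} treated toroidal domains. Duan, Ko and Lee \cite{DKL} allowed large amplitudes in convex domains when the relative entropy is small. Weakly inhomogeneous data are studied in \cite{AEP,GMM,GL}. All these constructions of unique solutions start close to a spatially homogeneous state. We know of no published result without such a condition in the containers considered here.

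As in \cite{AEP,GL}, we follow a reference solution until it is close to $\mu$ and then apply a stability theorem. Our reference solution solves, in the time $\tau=\eps t$, the \emph{orbit-averaged equation}
\begin{equation}\label{av}
\pa_\tau G=\Pi Q(G,G),\qquad G=\Pi G .
\end{equation}
In case (a) this is Carleman's equation. In cases (b) and (c) its solutions may depend on $x$. The proof has four steps.

First, we solve \eqref{be} for times of order $1/\eps$. A particle is reflected about $1/\eps$ times between collisions, so we do not differentiate trajectories. Instead the loss term absorbs the gain term up to a velocity average, which is controlled by an averaging lemma valid up to the wall. Second, we derive \eqref{av} and bound its solutions for all time. Collisions that can increase an $L^p$ norm involve orbits crossing at an angle, and the rate of such crossings is bounded by the mass. Third, we prove stability of $\mu$ uniformly in $\eps$. Fourth, we show that a slight random roughening of any wall makes the billiard almost ergodic.

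Several ideas are borrowed. The averaging lemma combines the method of \cite{GLPS,DLM} with the trace weight $(v\cdot n)^2$ of \cite{Mis}. The estimates of $Q^+$ descend from \cite{Car,Ark,MV}, and the compactness arguments from \cite{Lions,Des}. The RAGE theorem was applied to fast transport in \cite{CKRZ,KX}. Counting crossings goes back to Bony \cite{Bony}, and in case (c) we use an inequality of Serre \cite{Ser}. The splitting in the third step is that of \cite{Caf,AEP,GMM,GL}. The fourth step combines a Baire argument, as for polygons in \cite{KMS}, with random billiards in the sense of \cite{Fer}.

Section \ref{pre} contains the basic estimates. Sections \ref{loc}--\ref{gen} carry out the four steps, and Section \ref{end} completes the proofs.

{\it Notations:} We write $|f|_{l,p}=\|w_lf\|_{L^p(\R^3_v)}$ and
\[
[f]=\int_{\R^3}\jb v^{-4}f\,dv .
\]
By interpolation, a bounded sequence in $\X$ that converges locally in measure converges in $\X$.

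A sequence of containers $\Om_n$ is \emph{admissible} if either $\Om_n=\Om$ for all $n$, or $\Om_n\to\Om$ in $\D$ with $\Om$ ergodic. The second alternative is needed only for the last assertion of Theorem \ref{th2}. The transport group of $\Om_n$ is $S^n_t$. In the first alternative $\Pi_n=\Pi$. In the second, $\Pi_nf$ is the mean of $f$ over $x\in\Om_n$ and over the direction of $v$. In both, $\Pi_nS_t^n=S_t^n\Pi_n=\Pi_n$. When taking limits we extend functions by zero outside their containers.

\section{Preliminary}\label{pre}

We begin with the transport group.

\begin{lemma}\label{avl}
Let $\Om$ be a container.
\begin{itemize}
\item[(i)] For $\phi\in L^2(\R^3)$ and $T>0$, the map $f\mapsto\int S_tf\,\phi\,dv$ is compact from $L^2$ to $L^2((0,T)\times\Om)$.
\item[(ii)] If $1\le a\le2$ and $0\le1-\frac1b\le\frac{14}{13}(1-\frac1a)$, then
\begin{equation}\label{gain}
\|[S_tf]\|_{L^b((0,1)\times\Om)}\le C\|f\|_{0,a}.
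\end{equation}
\end{itemize}
Along an admissible sequence, $C$ is uniform, and the images of the unit balls in {\rm(i)} lie in one compact set.
\end{lemma}

We shall use \eqref{gain} with $(a,b)=(2,\frac{13}6)$, and with $a\ge1.485$, $b\le1.53$.

\begin{proof}
Let $h=S_th_0$. By density we may take $h_0$ bounded with bounded support. Integration along chords gives, in distributions on the whole space,
\[
(\pa_t+v\cdot\na_x)(h\one_\Om)=-(v\cdot n)h\,dS,
\]
and likewise for $h^2$. A Lipschitz domain carries a smooth vector field $\beta$ with $\beta\cdot n\ge1$ almost everywhere on its boundary. By specular symmetry,
\[
\int(v\cdot n)(\beta\cdot v)h^2\,dv=(\beta\cdot n)\int(v\cdot n)^2h^2\,dv .
\]
Testing the equation for $h^2$ with $\beta\cdot v$ therefore gives
\begin{equation}\label{trace}
\int_{-1}^2\int_{\pa\Om\times\R^3}(v\cdot n)^2h^2\,dS\,dv\,dt\le C\|h_0\|_{1,2}^2 .
\end{equation}
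Let $g=\zeta(t)h\one_\Om$, where $\zeta\in C_c^\infty(-1,2)$ equals $1$ on $[0,1]$, and let $s=(\pa_t+v\cdot\na_x)g$. The trace maps $H^{3/4}(\R^3)$ to $L^2(\pa\Om)$. Hence \eqref{trace} bounds $s$ in $L^2_{t,v}H_x^{-3/4}$ by $C\|h_0\|_{1,2}$.

Take $|\phi|\le w_{-3}$ and $\rho=\int g\phi\,dv$. Let $(z,k)$ be dual to $(t,x)$, so that $i(z+v\cdot k)\hat g=\hat s$. Splitting the $v$ integral at $|z+v\cdot k|=\alpha$, we get
\[
|\hat\rho|\le C(\alpha/|k|)^{1/2}|\hat g|_{0,2}+C(\alpha|k|)^{-1/2}|\hat s|_{0,2}.
\]
The choice $\alpha=|k|^{3/4}$ for $|k|\ge1$ bounds $\rho$ in $L^2_tH_x^{1/8}$. It is also bounded in $L^\infty_tL^2_x$, hence in $L^{13/6}_{t,x}$ by the Sobolev and H\"older inequalities. Moreover $\pa_t\rho$ is bounded in $L^2_tH^{-1}_x$.

Now put $h_0=w_{-1}f$. The Aubin--Lions lemma gives (i) for bounded $\phi$ of compact support, and the general case follows by approximation in operator norm. We also obtain \eqref{gain} for $(a,b)=(2,\frac{13}6)$. Interpolation with the trivial case $(1,1)$ gives (ii). The field $\beta$ and the trace constant can be chosen locally uniformly in $\D$, which proves the last statement.
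\end{proof}

\begin{lemma}\label{rage}
For every admissible sequence and every $\phi\in L^2(\R^3)$,
\[
\lim_{T\to\infty}\ \limsup_{n\to\infty}\ \sup_{\|f\|_{0,2}\le1}\ \frac1T\int_0^T\Big\|\int(S_t^nf-\Pi_nf)\phi\,dv\Big\|^2_{L^2_x}dt=0 .
\]
\end{lemma}

\begin{proof}
Suppose first that $\Om_n=\Om$. The generator of $S_t$ has no eigenvalue $iz\ne0$. Indeed, an eigenfunction would give the unit speed flow the eigenvalue $iz/r$ for a set of speeds $r$ of positive measure, whereas that flow has only countably many eigenvalues. So $S_t$ has continuous spectrum on $\ker\Pi$. For $g\in\ker\Pi$, bounding the operator norm by the Hilbert--Schmidt norm gives
\[
\sup_{\|f\|_{0,2}\le1}\frac1T\int_0^T|(S_tf,g)|^2dt\le\Big(\frac1{T^2}\int_0^T\!\!\int_0^T|(S_{t-s}g,g)|^2\,ds\,dt\Big)^{1/2}.
\]
The right side tends to zero by Wiener's theorem. By finite rank approximation, for every compact operator $A$ the time average of $\|AS_t(I-\Pi)f\|^2$ tends to zero uniformly on the unit ball. Apply this to the operator of Lemma \ref{avl}(i) on the unit time interval.

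Now let $\Om_n\to\Om$. Almost every trajectory in $\Om$ has finitely many reflections in bounded time, all transversal. Such a trajectory is the limit of the corresponding trajectories in $\Om_n$. Hence $S_t^n\to S_t$ strongly for each $t\in\R$, and clearly $\Pi_n\to\Pi$ strongly. If $f_n\rightharpoonup f$, duality gives $S^n_tf_n-\Pi_nf_n\rightharpoonup S_tf-\Pi f$. The velocity averages converge strongly by Lemma \ref{avl}. So for fixed $T$ the upper limit in $n$ is at most the supremum for $\Om$.
\end{proof}

Let $\K$ be the space of invariant functions of the form $a(x)+b(x)\cdot v+c(x)|v|^2$ with measurable coefficients.

\begin{lemma}\label{kill}
For an element of $\K$, the functions $a$ and $c$ are constant, and $b(x)=b_0+b_1\times x$ is tangent to $\pa\Om$. In cases {\rm(a)} and {\rm(b)}, $b=0$.
\end{lemma}

\begin{proof}
In a ball contained in $\Om$, an invariant $\psi$ satisfies $\psi(x,s(x-y))=\psi(y,s(x-y))$ for almost all $x,y,s$. Comparing powers of $s$ gives
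\[
a(x)=a(y),\qquad c(x)=c(y),\qquad (b(x)-b(y))\cdot(x-y)=0.
\]
Using four affinely independent points $y$, we see that $b$ is affine. Its linear part is then antisymmetric. These descriptions are global because $\Om$ is connected, and invariance at the wall gives $b\cdot n=0$. In case (a), $b\cdot v$ must be radial, so $b=0$. In case (b), a rigid field tangent to three planes with independent normals vanishes.
\end{proof}

We turn to the collision operator, which we use in Carleman's form
\[
Q^+(f,g)(v)=\iint f(u)g(q)\,\kappa\,du\,dq,\qquad \kappa=\pi^{-1}\delta\big((u-v)\cdot(q-v)\big).
\]
On the support of $\kappa$ we have $|u-v|\le|u-q|$ and $|v|^2\le|u|^2+|q|^2$. For fixed $u,v$, the measure $\kappa\,dq$ is $(\pi|u-v|)^{-1}$ times area on the plane through $v$ orthogonal to $u-v$. For fixed $u,q$, the measure $\kappa\,dv$ is uniform on the sphere with diameter $[u,q]$ and has mass $|u-q|$. By Archimedes' theorem, it gives mass at most $d$ to any slab of width $d$.

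\begin{lemma}\label{Ql}
We have
\begin{equation}\label{Qb}
|Q^+(f,g)|_{l,\infty}\le C|f|_{l+1,2}|g|_{l+1,2},\qquad |Q(h,h)|_{l,2}\le C|h|_{l+1,1}|h|_{l+1,2}.
\end{equation}
In particular $Q^+$ and $Q$ map bounded sets of $\X$ to bounded sets.

Let $E$ be a bounded set in space or in space-time. Suppose that $w_lF_n$ is bounded in $L^2(E\times\R^3)$ for each $l$, and that $\int F_n\phi\,dv\to\int F\phi\,dv$ in $L^2(E)$ for each $\phi\in L^2$. Then $Q^+(F_n,F_n)\to Q^+(F,F)$ and $\nu[F_n]\to\nu[F]$ locally in measure.
\end{lemma}

\begin{proof}
Fix $v$ and put $\bar f(\sigma)=\int_0^\infty f(v+r\sigma)r\,dr$. By Cauchy--Schwarz, $\|\bar f\|_{L^2(\S^2)}^2\le\pi|f|_{1,2}^2$. In polar coordinates,
\[
Q^+(f,g)(v)=\pi^{-1}(\bar f,\mathcal R\bar g)_{L^2(\S^2)},
\]
where $\mathcal R\bar g(\sigma)$ is the integral of $\bar g$ over the great circle orthogonal to $\sigma$. On spherical harmonics of degree $j$, the operator $\mathcal R$ is multiplication by $2\pi P_j(0)$, where $P_j$ is the Legendre polynomial. These numbers tend to zero, so $\mathcal R$ is bounded and compact.

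Since $w_l(v)\le w_l(u)w_l(q)$, the first bound follows. For the second, interpolate it with $|Q^+(h,h)|_{l,1}\le C|h|_{l+1,1}^2$ and use $|\nu[h]|\le Cw_1|h|_{1,1}$.

Finally, replace $\mathcal R$ by a finite rank approximation. The error in $Q^+(F_n,F_n)(\cdot,v)$ is uniformly small in $L^1(E)$. What remains is a finite sum of products of velocity averages, and these converge in $L^2(E)$, large velocities being controlled by the weights. The function $\nu[F_n](\cdot,v)$ is itself such an average. Dominated convergence in $v$ finishes the proof.
\end{proof}

The next lemma compares gain with loss. Given $l$ and $p$, define
\[
\kappa_1=\frac{w_l(v)}{w_l(q)}\,\one_{\{l\jb u\le\jb v\}}\,\kappa,\qquad
\kappa_2=\one_{\{\jb v\le l\jb u,\ |q-v|\le|u-v|\}}\,\kappa,
\]
\[
\T(\Sigma,f)=\iiint\Sigma(u)f(q)f(v)^{p-1}\kappa_2\,du\,dq\,dv .
\]
From the description of $\kappa$,
\begin{equation}\label{k2}
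\int\kappa_2\,dq\le|u-v|\one_{\{\jb v\le l\jb u\}},\qquad\int\kappa_2\,dv\le|u-q| .
\end{equation}

\begin{lemma}\label{wl}
There is an absolute constant $l_0\ge13$ such that the following holds for $l\ge l_0$, $p\ge3$ and $\eta>0$. Let $F,\Sigma\ge0$ be functions of $v$, and put $f=w_lF$ and $\tilde f=w_{l-1/p}F$. Then
\begin{align}
\int f^{p-1}w_lQ^+(F,F)\,dv&\le\frac14\int\nu[F]f^p\,dv+C\T(F,f),\label{w1}\\
\T(\Sigma,f)&\le\eta\int\nu[\Sigma]f^p\,dv+C_\eta|\Sigma|_{10,2}\,[\tilde f^{2p/3}]^{3/2}.\label{w2}
\end{align}
Moreover, for any $h$ and $g=w_{l_0}|h|$,
\begin{equation}\label{w3}
\int g\,w_{l_0}\big\{Q^+(\Sigma,|h|)+\Sigma\,\nu[|h|]\big\}dv\le\frac18\int\nu[\Sigma]g^2\,dv+C|\Sigma|_{l_0+5,2}\,|g|_{0,2}\,[g].
\end{equation}
\end{lemma}

\begin{proof}
We first show that, for $l\ge4$ and an absolute constant $C$,
\begin{equation}\label{k1}
\int\kappa_1\,dq\le\frac Cl|u-v|,\qquad\int\kappa_1\,dv\le\frac Cl|u-q| .
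\end{equation}
On the support of $\kappa_1$ we have $|u-v|\ge\jb v/2$ and $\jb q^2\ge(1-l^{-2})\jb v^2$. The integral of $\jb q^{-l}$ over a plane at distance $d$ from the origin is $2\pi\jb d^{2-l}/(l-2)$. This gives the first bound.

On the sphere with diameter $[u,q]$, the quantity $s=\jb v^2$ is an affine function of $v$. So it is uniformly distributed on an interval containing $\jb u^2$ and $\jb q^2$. Unless $\kappa_1$ vanishes on the sphere, this interval has length at least $\jb q^2/2$. Therefore
\[
\int\kappa_1\,dv\le\frac{2|u-q|}{\jb q^{l+2}}\int_0^{\jb q^2/(1-l^{-2})}s^{l/2}\,ds\le\frac Cl|u-q|.
\]
Since $f(q)f(v)^{p-1}\le f(q)^p+f(v)^p$, we can now fix $l_0$ so that, for $l\ge l_0$ and all $p\ge1$,
\begin{equation}\label{far}
\iiint\Sigma(u)f(q)f(v)^{p-1}\kappa_1\le\frac18\int\nu[\Sigma]f^p\,dv .
\end{equation}

In $Q^+(F,F)$, either one of $l\jb u$, $l\jb q$ is at most $\jb v$, or neither is. By the symmetry in $u$ and $q$,
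\begin{equation}\label{split}
w_lQ^+(F,F)\le2\iint F(u)f(q)(\kappa_1+l^l\kappa_2)\,du\,dq .
\end{equation}
Together with \eqref{far}, this proves \eqref{w1}.

For \eqref{w2}, distinguish whether $f(q)\le\eta f(v)$ to get
\[
f(q)f(v)^{p-1}\le\eta f(v)^p+C_\eta f(q)^{p/3}f(v)^{2p/3}.
\]
The first term is handled by \eqref{k2}. On the support of $\kappa_2$, both $\jb v$ and $\jb q$ are at most $3l\jb u$, so $1\le C\jb u^9\jb v^{-5}\jb q^{-4}$. By \eqref{Qb}, the second term contributes at most
\[
C_\eta[w_{-1}f^{2p/3}]\;|Q^+(w_9\Sigma,w_{-4}f^{p/3})|_{0,\infty}\le C_\eta|\Sigma|_{10,2}\,[w_{-1}f^{2p/3}]^{3/2}.
\]
It remains to note that $w_{-1}f^{2p/3}\le\tilde f^{2p/3}$.

In \eqref{w3}, the part of $Q^+$ with $l_0\jb u\le\jb v$ is covered by \eqref{far} with $p=2$. On the rest, $w_{l_0}(v)\le C\jb v^{-4}w_{l_0+4}(u)$, and \eqref{Qb} applies. The last term is bounded by Cauchy--Schwarz, since $\nu[|h|]\le Cw_1[g]$.
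\end{proof}

We shall use \eqref{w3} together with the identity
\begin{equation}\label{diff}
Q(F,F)-Q(F',F')=Q^+(\Sigma,h)-\tfrac12\Sigma\,\nu[h]-\tfrac12\nu[\Sigma]h,\qquad \Sigma=F+F',\ h=F-F'.
\end{equation}

\section{Local existence on the collisional time scale}\label{loc}

In this section $\Om$ is any container, and constants are uniform along admissible sequences. The norm that controls the solution is
\[
N(F)=\|F\|_{l_0,50}.
\]

\begin{proposition}\label{locp}
Solutions of \eqref{be} are unique. There is $c_0>0$ such that the following holds whenever $K\ge1$ and $\eps K\le c_0$.
\begin{itemize}
\item[(i)] If $0\le F_0\in\X$ and $N(F_0)\le K$, a solution exists on $[0,c_0/(\eps K)]$ and satisfies $N(F(t))\le2K$.
\item[(ii)] If a solution satisfies $N(F(t))\le K$ on $[0,t_*]$, then $\|F(t)\|_{l,p}\le C(1+\eps t)^C$ on that interval. Here $C$ depends only on $\Om,l,p,K$ and on bounds for finitely many norms of $F_0$.
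\end{itemize}
\end{proposition}

\begin{proof}
\emph{A priori estimates.} Let $l\ge l_0$ and $p\ge50$, and let $I=[t_0,t_1]$ have length at most one. Introduce the maximal function along trajectories,
\[
F^*=\sup_{t\in I}S_{t_0-t}F(t).
\]
By H\"older's inequality, $|F|_{10,2}\le C[\tilde f^{2p/3}]^{3/(2p)}$. So \eqref{w1} and \eqref{w2} give
\[
\int f^{p-1}w_lQ^+(F,F)\,dv\le\frac12\int\nu[F]f^p\,dv+C[\tilde f^{2p/3}]^{\frac32(1+\frac1p)} .
\]
Let $0.99p\le s\le p$. Since $F(t)\le S_{t-t_0}F^*$, we may apply \eqref{gain} to the last term with $a=3s/(2p)$ and $b=\frac32(1+\frac1p)$. Its integral over $I\times\Om$ is at most $C\|F^*\|_{l-1/p,s}^{p+1}$.

Let $J_+$ and $J_-$ be the integrals over $I\times\Om\times\R^3$ of $\eps pf^{p-1}w_lQ^+(F,F)$ and $\eps p\,\nu[F]f^p$. We have shown that
\[
J_+\le\tfrac12J_-+C\eps\|F^*\|_{l-1/p,s}^{p+1}.
\]
The chain rule along trajectories gives
\[
\|F(t_1)\|^p_{l,p}=\|F(t_0)\|_{l,p}^p+J_+-J_-,\qquad\|F^*\|_{l,p}^p\le\|F(t_0)\|_{l,p}^p+J_+ .
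\]
In particular $J_-\le\|F(t_0)\|_{l,p}^p+J_+$. It follows that
\begin{align}
\|F(t_1)\|_{l,p}^p&\le\|F(t_0)\|_{l,p}^p+C\eps\|F^*\|_{l-1/p,s}^{p+1},\label{win1}\\
\|F^*\|_{l,p}^p&\le2\|F(t_0)\|_{l,p}^p+C\eps\|F^*\|_{l-1/p,s}^{p+1}.\label{win2}
\end{align}

Take $l=l_0$ and $s=p=50$, and suppose $N(F(t_0))\le2K$. The quantity $N(F^*)$ is continuous in $t_1$, so for small $c_0$ inequality \eqref{win2} gives $N(F^*)\le4K$. By \eqref{win1}, $N(F)^{50}$ then increases by at most $C\eps K^{51}$ on $I$. Summing over consecutive unit intervals gives the bound in (i).

For (ii), suppose that on consecutive unit intervals $\|F^*\|_{l-1/p,s}$ grows at most polynomially in $\eps t$. By \eqref{win1} and \eqref{win2}, so does $\|F^*\|_{l,p}$. Start from $(l_0,50)$. First raise $l$ in steps of $1/50$, with $s=p=50$. Then raise $p$, with $s=0.99p$. All other norms follow by H\"older's inequality.

\emph{Existence.} Replace $F_0$ by $\min(F_0,m)\one_{\{|v|\le m\}}$. In the spirit of \cite{DL}, multiply the collision kernel, in both gain and loss, by
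\[
\min(1,m/|u-q|)\Big(1+m^{-1}\int F\,dv\Big)^{-1},
\]
where $|u-q|$ is the relative speed. The new operator $Q_m$ is Lipschitz on the positive cone of $L^1$, and its collision frequency is at most $m^2$. Because $|u-v|\le|u-q|$, the bounds \eqref{k2} and \eqref{k1} hold with the same truncation on their right sides. By \eqref{split}, the positive map $F\mapsto Q_m(F)+m^2F$ therefore grows at most linearly in each norm $\|\cdot\|_{l,\infty}$. Picard iteration gives a global solution $F_m\ge0$ with values in $\X$. For the same reason, \eqref{w1}, \eqref{w2} and the a priori estimates hold uniformly in $m$.

On $[0,c_0/(\eps K)]$, the functions $F_m$ and $Q_m(F_m)$ are thus bounded in $\X$. Also $Q_m(F_m)-Q(F_m,F_m)\to0$ in $L^1$. On an interval of length $\delta$, the function $F_m$ differs from a free solution by $O(\delta)$ in $L^2$. So its velocity averages are precompact by Lemma \ref{avl}. By Lemma \ref{Ql}, any weak limit is a solution.

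\emph{Uniqueness.} Let two solutions agree at $t_0$, and use the notation of \eqref{diff} and \eqref{w3}. The argument that gave \eqref{win2} now gives
\[
\|g^*\|_{0,2}^2\le C\int_I\int_\Om|\Sigma|_{l_0+5,2}\,|g|_{0,2}\,[g]\,dx\,dt\le C|I|^{1/2}\|g^*\|_{0,2}^2 .
\]
Here we used \eqref{gain} and H\"older's inequality with $\frac1{26}+\frac12+\frac6{13}=1$. Hence $g=0$ on a short interval, and we iterate.
\end{proof}

Solutions are continuous in time with values in $\X$. They conserve $\int F\psi\,dx\,dv$ for every $\psi\in\K$.

\section{Global bounds for the orbit-averaged equation}\label{avs}

A solution of \eqref{av} is a nonnegative invariant function, locally bounded in $\tau$ with values in $\X$, which satisfies the equation in integral form. We first show that such solutions describe the limit $\eps\to0$. In this section, solutions of \eqref{be} are written as functions of $\tau=\eps t$.

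\begin{lemma}\label{fast}
Let $\Om_n$ be admissible and let $\eps_n\to0$. Suppose that $f_n$ and $s_n$ are bounded in $L^\infty(0,T;L^2)$ and satisfy $(\pa_\tau+\eps_n^{-1}v\cdot\na_x)f_n=s_n$ along the billiard trajectories of $\Om_n$. Then, along a subsequence, $s_n\rightharpoonup s$, and $\Pi_nf_n(\tau)\rightharpoonup f(\tau)$ for every $\tau$. The limit $f$ is invariant, $\pa_\tau f=\Pi s$, and
\[
\int f_n\phi\,dv\to\int f\phi\,dv\quad\text{in }L^2_{\tau,x},\qquad\phi\in L^2(\R^3).
\]
In particular $f_n\rightharpoonup f$.
\end{lemma}

\begin{proof}
We have $\pa_\tau\Pi_nf_n=\Pi_ns_n$. The Arzel\`a--Ascoli theorem in the weak topology gives $f$ and its equation. The velocity averages of $\Pi_nf_n(\tau)$ converge strongly, by Lemma \ref{avl}.

Divide $[0,T]$ into intervals of length $\eps_nT_1$. On each of them $f_n$ differs from a free solution by $O(\eps_nT_1)$ in $L^2$. Let $n\to\infty$ and then $T_1\to\infty$. Lemma \ref{rage} shows that the velocity averages of $f_n-\Pi_nf_n$ tend to zero.
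\end{proof}

\begin{proposition}\label{lim}
Let $\Om_n$ be admissible and let $\eps_n\to0$. Let $F_n$ solve \eqref{be} in $\Om_n$ for $0\le\tau\le T$, with $F_n(0)\le\Gamma$ and $\sup_{n,\tau}N(F_n(\tau))<\infty$. Along a subsequence, $\Pi_nF_n(\tau)\rightharpoonup G(\tau)$, where $G$ solves \eqref{av} and $G(0)\le\Gamma$.

Moreover, if $\Pi\nu[G(\tau)]\ge a(\tau)\ge0$, then for $l\ge0$ and even $p$,
\begin{equation}\label{osc}
\|F_n(\tau)-G(\tau)\|_{l,p}\le\|\Gamma\|_{l,p}\exp\Big(-\int_0^\tau a\Big)+o(1)
\end{equation}
as $n\to\infty$, uniformly on $[0,T]$.
\end{proposition}

When $\Om_n$ varies, $G$ is independent of $x$, and in \eqref{osc} it is regarded as a function on $\Om_n\times\R^3$.

\begin{proof}
By Proposition \ref{locp}(ii), $F_n$ is bounded in $\X$. Lemmas \ref{fast} and \ref{Ql} give a limit $G$, together with strong convergence of $Q^+(F_n,F_n)$ and $\nu[F_n]$. Thus $G$ solves \eqref{av}.

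Let $h_n=F_n-G$ and $y_n=\|h_n\|_{l,p}^p$. Then
\[
\frac{y_n'}p=\int w_l^ph_n^{p-1}\big\{Q^+(F_n,F_n)-\nu[F_n]G-\Pi Q(G,G)\big\}-\int\nu[F_n](w_lh_n)^p .
\]
By the chain rule, Lemma \ref{fast} applies to $w_l^ph_n^{p-1}$ and to $(w_lh_n)^p$. Their weak limits are therefore invariant. Call the second one $Y$.

The expression in braces converges strongly to $(I-\Pi)Q(G,G)$, which is orthogonal to invariant functions. The $y_n$ are uniformly Lipschitz, and their limit $y=\int Y$ satisfies
\[
y'=-p\int\Pi\nu[G]\,Y\le-pay.
\]
Since $|h_n(0)|\le\Gamma$, this proves \eqref{osc}.
\end{proof}

The geometry of the container enters through the next lemma. Write $v_\perp=(v_1,v_2)$, and let $\alpha(u,v)\in[0,\pi]$ be the angle between $u_\perp$ and $v_\perp$. Put
\[
\chi(u,v)=\sin\alpha\ \text{ in cases (a), (b)},\qquad\chi(u,v)=\sin^2\alpha\ \text{ in case (c)}.
\]

\begin{lemma}\label{cross}
In each of the three cases, all invariant $f,g\ge0$ satisfy
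\begin{equation}\label{cr}
\int_\Om\iint f(x,u)g(x,v)\chi(u,v)\,du\,dv\,dx\le C\|f\|_{0,1}\|g\|_{0,1}.
\end{equation}
\end{lemma}

\begin{proof}
In case (a), $f$ and $g$ do not depend on $x$ and the claim is clear.

In a cylinder, monotone convergence lets us assume that $f,g$ are bounded and supported where $|v|$ and $1/|v_\perp|$ are bounded. Unfold the vertical motion to $x_3\in\R/2L\Z$. For almost every $v_3$, the $j$th Fourier coefficient of $f$ is either zero or an eigenfunction of the planar flow with frequency $\pi jv_3/L$. As in Lemma \ref{rage}, the planar flow on $\omega\times\R^2$ has no nonzero eigenfrequency. So $f$ and $g$ do not depend on $x_3$.

Integrate in the vertical velocities. It remains to prove \eqref{cr} for invariant functions on $\omega\times\R^2$. Multiplying $f$ and $g$ by powers of the speed, we must show that
\begin{equation}\label{cr2}
\int_\omega\iint f(x,u)g(x,v)|u\wedge v|^j\le C\int|u|^jf\int|v|^jg,
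\end{equation}
with $j=1$ in case (b) and $j=2$ in case (c).

In case (b), let $f_u(s)$ be the sum of the values of $f(\cdot,u)$ on the chords of the line $x\wedge u=s$. Then $f(x,u)\le f_u(x\wedge u)$. The map $x\mapsto(x\wedge u,x\wedge v)$ has Jacobian $|u\wedge v|$. So the left side of \eqref{cr2} is at most
\[
\iint f_u(s)\,ds\,du\iint g_v(s)\,ds\,dv=\int_{\gamma_-}f\,d\gamma\int_{\gamma_-}g\,d\gamma .
\]
By invariance, $\int_{\gamma_-}f\,d\gamma=\int|u|f\,r\,dx\,du$, where $r(x,u)$ counts the reflections along the next unit of length. In a polygon $r$ is bounded, because a trajectory in a wedge of angle $\vartheta$ has at most $\lceil\pi/\vartheta\rceil$ reflections.

In case (c) we use the following inequality of Serre \cite{Ser}. If $A$ is a bounded, compactly supported field of nonnegative symmetric matrices on $\R^2$ whose divergence is a finite measure, then
\[
\int\det A\,dx\le C\|\operatorname{div}A\|^2,
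\]
where the norm is total mass. Take $A_f=\one_\omega\int u\otimes u\,f\,du$. Then $\operatorname{div}A_f=-n\big(\int(u\cdot n)^2f\,du\big)dS$. Testing with a field $\beta$ as in Lemma \ref{avl} gives $\|\operatorname{div}A_f\|\le C\int|u|^2f$. Normalize $\int|u|^2f=\int|v|^2g=1$. Then \eqref{cr2} follows from
\[
\det(A_f+A_g)=\det A_f+\det A_g+\iint f(x,u)g(x,v)|u\wedge v|^2\,du\,dv .\qedhere
\]
\end{proof}

The weight $\chi$ vanishes when $u$ and $v$ lie in one vertical plane. The next lemma shows that this degeneracy is absorbed by the loss term.

\begin{lemma}\label{ang}
Let $0\le\Sigma\le G$ and $f\ge0$ be functions of $v$, with $G$ even in case {\rm(c)}. For every $\eta>0$,
\[
\T(\Sigma,f)\le\eta\int\nu[G]f^p\,dv+C_\eta\iint\jb u\Sigma(u)f(v)^p\chi(u,v)\,du\,dv .
\]
\end{lemma}

\begin{proof}
Let $n_u$ be a horizontal unit vector orthogonal to $u$, so that $|n_u\cdot v|\le|v|\sin\alpha$. Put $d=|u-v|$ in cases (a) and (b), and $d=|v|$ in case (c). Let $W$ be the set of $(u,v)$ with $|n_u\cdot v|\ge\delta d$.

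On $W$, use $f(q)f(v)^{p-1}\le\eta f(q)^p+C_\eta f(v)^p$ and \eqref{k2}. If $(u,v)\in W$ and $\jb v\le l\jb u$, then in every case $|u-v|\le C_\delta\jb u\chi(u,v)$. So this part has the required form.

Off $W$, use $f(q)f(v)^{p-1}\le\eta f(v)^p+C_\eta f(q)^p$. The first term is handled by \eqref{k2}. For the second, fix $u$ and $q$. In cases (a) and (b), $d\le|u-q|$, so $v$ lies in a slab of width $2\delta|u-q|$. In case (c), $d\le|u-q|+|u+q|$, and
\[
\int\Sigma(u)|u+q|\,du\le\nu[G](q)
\]
because $G$ is even. By Archimedes' theorem, the second term contributes at most $4\delta C_\eta\int\nu[G]f^p$. Choose $\delta$ small and rename $\eta$.
\end{proof}

\begin{proposition}\label{glob}
In any of the cases {\rm(a)--(c)}, let $G$ solve \eqref{av}. Suppose that $G(0)$ satisfies \eqref{data} and is even in case {\rm(c)}. Then
\begin{equation}\label{exp}
N(G(\tau))\le N(\Gamma)e^{C_*\tau},
\end{equation}
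where $C_*$ depends only on $\Om$. If $G$ is defined on $[0,\infty)$, then:
\begin{itemize}
\item[(i)] $\Pi\nu[G(\tau)]\ge c>0$ outside a set of times of finite measure;
\item[(ii)] $G$ is bounded in $\X$;
\item[(iii)] $G(\tau_j)\to\mu$ in $\X$ along some sequence $\tau_j\to\infty$.
\end{itemize}
\end{proposition}

\begin{proof}
\emph{Growth.} Mass and energy are conserved. Solutions of \eqref{av} are unique. Indeed, for the difference of two solutions, \eqref{diff}, \eqref{w3} and \eqref{gain} give $\frac d{d\tau}\|g\|^2_{0,2}\le C\|g\|_{0,2}^2$, because $g$ is invariant. Both $\Pi$ and $Q$ commute with $v\mapsto-v$. Hence $G$ remains even in case (c).

Let $l\ge l_0$, $p\ge50$, $f=w_lG$ and $Y=\|G\|_{l,p}^p$. Since $f$ is invariant, \eqref{w1} gives
\begin{equation}\label{Y}
\frac{Y'}p=\int f^{p-1}w_lQ(G,G)\le-\frac34\int\nu[G]f^p+C\int_\Om\T(G,f)\,dx .
\end{equation}
By Lemmas \ref{ang} and \ref{cross}, $Y'\le C\|G\|_{1,1}Y\le CY$. This proves \eqref{exp}.

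\emph{Entropy.} Write $G_*=G(u)$, $G'=G(v')$ and $G'_*=G(u')$, and let
\[
\mathcal E(G)=\frac1{16\pi}\int|v-u|(G'G'_*-GG_*)\log\frac{G'G_*'}{GG_*}\,d\sigma\,du\,dv\,dx .
\]
For $G_\delta=G+\delta\mu$, the function $\log G_\delta$ is invariant. Consequently
\[
\frac d{d\tau}\int G_\delta\log G_\delta=\int Q(G,G)\log G_\delta=-\mathcal E(G_\delta)+O(\delta|\log\delta|),
\]
locally uniformly in $\tau$. Let $\delta\to0$ and use Fatou's lemma. We find that $\int G\log G$ is at most its initial value. It is also at least $\int\mu\log\mu$, so $\int_0^\infty\mathcal E(G)\,d\tau<\infty$.

Let $\mu_\theta$ be the centered Maxwellian of density one and temperature $\theta$. We claim that if $G_j=G(\tau_j)$ and $\mathcal E(G_j)\to0$, then a subsequence converges in $\|\cdot\|_{1,1}$ to some $\mu_\theta$ with $\theta_0\le\theta\le1$. Here $\theta_0>0$ depends only on the initial entropy.

The functions $g_j=\mu\sqrt{G_j}$ are invariant and bounded in each weighted $L^2$. Pass to a weak limit $g$. By Lemmas \ref{avl} and \ref{Ql}, $Q^+(g_j,g_j)$ and $\nu[g_j]$ converge locally in measure. The inequality $4(\sqrt a-\sqrt b)^2\le(a-b)\log(a/b)$ gives
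\[
\|Q(g_j,g_j)\|_{0,1}\le C\mathcal E(G_j)^{1/2}\to0 .
\]
So $g_j\nu[g_j]$ converges locally in measure. Over the points $x$ with $g(x,\cdot)\ne0$ we have $\nu[g]>0$, and hence $g_j$ converges there. Over the other points $g_j\to0$ locally in $L^1$, being nonnegative and weakly null. The bounds on entropy and energy now give $G_j\to G_\infty$ in $\|\cdot\|_{1,1}$. By Fatou's lemma, $\mathcal E(G_\infty)=0$.

By the equality case of the $H$-theorem \cite{CIP}, $G_\infty(x,\cdot)$ is zero or a Maxwellian for almost every $x$. The indicator of $\{G_\infty>0\}$ thus belongs to $\K$, and by Lemma \ref{kill} it equals $1$. Hence $\log G_\infty\in\K$. Its coefficient $b$ vanishes, by Lemma \ref{kill} or by evenness. The bounds on mass, energy and entropy complete the proof of the claim.

It follows that, for every $\delta>0$, the set
\[
E_\delta=\Big\{\tau:\ \min_{\theta_0\le\theta\le1}\|G(\tau)-\mu_\theta\|_{1,1}>\delta\Big\}
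\]
has finite measure, since $\mathcal E(G)$ has a positive lower bound on it.

\emph{Dissipation.} Let $\tau\notin E_\delta$, and let $M=\mu_\theta$ attain the minimum. We have $|u-v|\ge|u_\perp|\chi(u,v)$, and $\int M(u)|u_\perp|\chi(u,v)\,du\ge2c$ with $c=c(\theta_0)>0$. Apply \eqref{cr} to $|u||G-M|$ and an arbitrary invariant $g\ge0$. This gives
\[
\int\nu[G]\,g\ge(2c-C\delta)\|g\|_{0,1}.
\]
For small $\delta$ this is (i).

In \eqref{Y}, split the first argument of $\T$ as $\min(G,M)+(G-M)_+$. Use \eqref{w2} and \eqref{gain} for the first part, and Lemmas \ref{ang} and \ref{cross} for the second. With $C$ independent of $\delta$, we get
\[
\frac{Y'}p\le-\frac c2Y+C\|G\|_{l-1/p,\,0.99p}^p+C\delta Y .
\]
For every $\eta>0$,
\[
\|G\|_{l-1/p,\,0.99p}\le\eta\|G\|_{l,p}+C_\eta\|G\|_{0,1}.
\]
This follows from H\"older's inequality for large $|v|$, since $w_{-99}$ is integrable, and from interpolation for bounded $|v|$.

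Choose $\eta$ and $\delta$ small, depending on $l$ and $p$. Then $Y'\le-cY+C$ off $E_\delta$, while $Y'\le CY$ on $E_\delta$. Since $|E_\delta|<\infty$, Gronwall's lemma gives (ii).

Finally, take $\tau_j\to\infty$ with $\mathcal E(G(\tau_j))\to0$. By (ii), the convergence to $\mu_\theta$ holds in $\X$. Conservation of energy then forces $\theta=1$.
\end{proof}

\section{Exponential decay around the Maxwellian, uniformly in the Knudsen number}\label{sm}

\begin{proposition}\label{smp}
Let $\Om$ be a container. There are $l_1$, an even $p_1$, and positive $\delta_0,\eps_1,\lambda,C$ with the following property. Suppose that $\eps\le\eps_1$, $0\le F_0\in\X$, and
\[
\|F_0-\mu\|_{l_1,p_1}\le\delta_0,\qquad\int(F_0-\mu)\psi\,dx\,dv=0\quad\text{for all }\psi\in\K.
\]
Then the solution is global, and
\[
N(F(t))\le C,\qquad\|F(t)-\mu\|_{l_0,2}\le Ce^{-\lambda\eps t}.
\]
If $\Om_n\to\Om$ in $\D$ and $\Om$ is ergodic, the same holds in $\Om_n$ for large $n$, with uniform constants and with $\K=\operatorname{span}\{1,|v|^2\}$.
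\end{proposition}

\begin{proof}
Put $h=F-\mu$ and $\LL h=Q(\mu,h)+Q(h,\mu)$. In this proof $\|\cdot\|$ is the norm of $H=L^2(\mu^{-1}dx\,dv)$. Let $P$ be the orthogonal projection, at each $x$, onto the span of $\mu$, $v_i\mu$ and $|v|^2\mu$. We use two classical facts \cite{CIP}. The operator $\LL+\nu[\mu]$ is bounded and symmetric on $H$, and
\[
(\LL g,g)_H\le-\lambda_0\|(I-P)g\|^2\quad\text{for some }\lambda_0>0.
\]

\emph{Linear decay.} Let $U(t)$ be the contraction semigroup of $-v\cdot\na_x+\eps\LL$ on $H$. It fixes $\K\mu$ pointwise and preserves its orthogonal complement $H_0$.

By Lemma \ref{avl}, $P\Pi$ is compact. Its norm on $H_0$ is less than one, since a vector attaining norm one would satisfy $g=\Pi g=Pg$ and so belong to $\K\mu$. When $\Om_n$ varies, $P\Pi_n=0$ on $H_0$. Lemma \ref{rage} therefore gives $T_1,c>0$ such that
\[
\frac1{T_1}\int_0^{T_1}\|PS_tg\|^2\,dt\le(1-2c)\|g\|^2,\qquad g\in H_0 .
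\]
Duhamel's formula gives
\[
\|P(U(t)-S_t)g\|\le C\|w_{-1}(U(t)-S_t)g\|\le C\eps t\|g\|.
\]
For small $\eps$, the energy inequality thus yields
\[
\|g\|^2-\|U(T_1)g\|^2\ge2\eps\lambda_0T_1\big(\|U(T_1)g\|^2-(1-c)\|g\|^2\big).
\]
Hence $\|U(T_1)g\|\le(1-c'\eps)\|g\|$, and $\|U(t)\|\le Ce^{-c''\eps t}$ on $H_0$.

\emph{Polynomial weights.} The right side of \eqref{diff} with $\Sigma=2\mu$ is $\LL h$. Apply \eqref{w3}, together with
\[
[g]\le C|\one_{\{|v|\le R\}}g|_{0,2}+CR^{-5/2}|g|_{0,2}.
\]
For large $R$ and $\Lambda$, the multiplier $\mathcal A=\Lambda\one_{\{|v|\le R\}}$ then satisfies
\[
\int w_{l_0}^2\,h\,(\LL-\mathcal A)h\,dv\le-c|h|_{l_0,2}^2 .
\]
Given the solution $h$, let $h_2$ solve in $H$ the linear problem
\[
(\pa_t+v\cdot\na_x)h_2=\eps\LL h_2+\eps\mathcal A(h-h_2),\qquad h_2(0)=0,
\]
with specular reflection. Then $h_1=h-h_2$ satisfies
\[
(\pa_t+v\cdot\na_x)h_1=\eps(\LL-\mathcal A)h_1+\eps Q(h,h),
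\]
so that $\frac d{dt}\|h_1\|_{l_0,2}\le-c\eps\|h_1\|_{l_0,2}+\eps\|Q(h,h)\|_{l_0,2}$.

By the conservation laws, the component of $h_2$ in $\K\mu$ is bounded by $C\|h_1\|_{l_0,2}$. Its component in $H_0$ is estimated by Duhamel's formula and the decay of $U$, because $\|\mathcal Ah_1\|\le C\|h_1\|_{l_0,2}$. For some $\lambda>0$ and $C_1\ge1$ we obtain
\begin{equation}\label{duh}
\|h(t)\|_{l_0,2}\le C_1\delta_0e^{-2\lambda\eps t}+C_1\eps\int_0^te^{-2\lambda\eps(t-s)}\|Q(h,h)(s)\|_{l_0,2}\,ds .
\end{equation}

\emph{The nonlinear term.} Put $e(t)=\delta_0e^{-\lambda\eps t}$. Consider the largest interval on which
\begin{equation}\label{boot}
N(F(t))\le N(\mu)+1,\qquad\|h(t)\|_{l_0,2}\le2C_1e(t).
\end{equation}
On it all norms grow at most polynomially in $\eps t$, by Proposition \ref{locp}(ii). Interpolation gives
\begin{equation}\label{int}
\|h(t)\|_{l,p}\le Ce(t)^a\qquad\text{for }l\ge0,\ p\ge2,\ 0<a<2/p .
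\end{equation}
We use \eqref{int} finitely many times. We choose $(l_1,p_1)$ so that $\|F_0\|_{l_1,p_1}$ controls all the constants involved.

By \eqref{Qb}, and by \eqref{int} with $p=2$ and $p=4$,
\[
\|h\|_{l_0+5,2}+\|\LL h+Q(h,h)\|_{l_0+5,2}\le Ce(t)^{0.99}.
\]
On an interval $I=[t_0,t_1]$ of length at most one, Duhamel's formula therefore gives $|h(t)|\le S_{t-t_0}h^*$ with $\|h^*\|_{l_0+5,2}\le Ce(t_0)^{0.99}$. By \eqref{Qb}, \eqref{gain}, and \eqref{int} with $p=26$,
\[
\int_I\|Q(h,h)\|_{l_0,2}\,dt\le C\big\||h|_{l_0+1,1}\big\|_{L^{13/6}(I\times\Om)}\big\||h|_{l_0+1,2}\big\|_{L^{26}(I\times\Om)}\le Ce(t_0)^{0.99+0.07}.
\]
Inserting this in \eqref{duh} gives $\|h(t)\|_{l_0,2}\le(C_1+C\delta_0^{0.06})e(t)$. Also $N(h)\le C\delta_0^{0.03}$ by \eqref{int}. For small $\delta_0$, both inequalities in \eqref{boot} are strictly improved. By Proposition \ref{locp}(i) and continuity, they hold for all time.
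\end{proof}

\section{Ergodicity of generic containers}\label{gen}

\begin{proposition}\label{genp}
The ergodic containers form a dense $G_\delta$ subset of $\D$.
\end{proposition}

\begin{proof}
In this proof $|v|=1$. For $\psi\in C(\overline B\times\S^2)$, with mean $\bar\psi$ over $\Om\times\S^2$, put
\[
e_\psi(\Om)=\|\Pi\psi-\bar\psi\|_{L^2}=\inf_{T>0}\Big\|\frac1T\int_0^TS_t\psi\,dt-\bar\psi\Big\|_{L^2}.
\]
The flows depend continuously on the container, as in Lemma \ref{rage}. So $e_\psi$ is upper semicontinuous on $\D$. Ergodicity means that $e_\psi=0$ for a countable dense family of $\psi$. By Baire's theorem, it suffices to show that $e_\psi$ takes arbitrarily small values in every neighborhood of a polynomial $\xi\in\D$. Let $\Om=\{\xi<0\}$, and fix a small $\eta>0$.

\emph{Step 1: a rough wall.} For small $r>0$, tile space by cubes $J$ of side $r^{1/2}$. Position the tiling so that the part of $\pa\Om$ within distance $r^{3/4}$ of the faces has area $O(r^{1/4})$. This is possible by averaging over translations. Take independent phases $\theta_J$, uniform in $\R^3/\Z^3$, and set
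\[
Z=\bigcup_JJ\cap r(\Z^3+\theta_J),\qquad\Om_r=\{x\in B:\ \xi(x)<\eta\dist(x,Z)\}.
\]
The function $\dist(\cdot,Z)$ is $1$-Lipschitz and at most $2r$. So $\Om_r$ is a container, obtained by adding to $\Om$ a layer of thickness $O(r)$.

Its boundary is smooth almost everywhere. Indeed, within distance $2r$ of $y\in Z$, the Hessian of $\xi-\eta|\cdot-y|$ does not vanish on any plane. So the zero set of this function meets the Voronoi faces of $Z$ in sets of zero area.

Mollifying $\dist(\cdot,Z)$ gives elements of $\D$ within $O(\eta)$ of $\xi$. Their defining functions converge uniformly, and in $C^1$ near each smooth boundary point. Hence their flows converge almost everywhere to the flow of $\Om_r$. It is therefore enough to prove that
\begin{equation}\label{goal}
\mathbb E\,e_\psi(\Om_r)^2\to0\qquad\text{as }r\to0.
\end{equation}

Let $\gamma_\pm$ be the phase boundaries of the smooth container $\Om$, with $d\gamma$ normalized to mass one. A trajectory of $\Om_r$ which leaves $\Om$ makes an excursion into the layer, returns, and follows a chord of $\Om$. By Poincar\'e recurrence this defines a map $\mathsf B_r$ of $\gamma_+$ which preserves $d\gamma$. The point of return also has law $d\gamma$, on $\gamma_-$.

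\emph{Step 2: the limiting reflection law.} For $(x,v)\in\gamma_+$ put $e=\na\xi(x)$. Consider the billiard in
\[
\{y\in\R^3:\ e\cdot y<\eta\dist(y,\Z^3+\theta)\},
\]
with $\theta$ uniform, and the ray issued from $0$ with velocity $v$. Translating the starting point along the plane $e\cdot y=0$ amounts to changing $\theta$. So, as in Section 1.2, for almost every $(v,\theta)$ the ray has locally finitely many reflections, all transversal and at smooth points.

It also returns to the plane for almost every $(v,\theta)$. Otherwise, the nonreturning rays entering through a disc of radius $t$ during a time $t$ would fill an expected phase volume $ct^3$. But they lie in a part of the layer of volume $O(t^2)$. Let $v'$ be the velocity at the return.

The wall is a union of convex sets $\{e\cdot y\ge\eta|y-y_i|\}$, with $y_i\in\Z^3+\theta$. For $e\cdot y_i\neq0$, each is bounded by a sheet of a two-sheeted hyperboloid, which has positive curvature. Reflection on such a surface turns a parallel pencil into a strictly divergent one. Free flight and further such reflections keep it strictly divergent; this is the basic property of dispersing billiards \cite{SC}. At least one reflection occurs, and varying $\theta$ moves the ray parallel to itself relative to the obstacles. Hence $\theta\mapsto v'$ is a submersion almost everywhere. In particular the law of $v'$ has no atoms.

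Define a Markov chain $z_j=(x_j,v_j)$ on $\gamma_+$ as follows. Start with law $d\gamma$. At each step, replace $v_j$ by $v'$, using a fresh phase, and follow the chord of $\Om$. Let $\mathsf P$ be its transition operator. Since $v'$ has no atoms, the points $x_j$ are almost surely distinct.

\emph{Step 3: convergence to the chain.} Let $z_j^r=(x_j^r,v_j^r)=\mathsf B_r^jz_0$. We show by induction on $j$ that $(z_0^r,\dots,z_j^r)$ converges in law to $(z_0,\dots,z_j)$. This also shows that each $z_j$ has law $d\gamma$, so that the chain is defined almost surely.

With probability tending to one, the points $x_0^r,\dots,x_j^r$ lie in different cubes, at distance at least $r^{3/4}$ from the faces, and the earlier excursions have length $o(r^{3/4})$. Then the trajectory up to $z_j^r$ has not involved the phase of the cube $J$ containing $x_j^r$. So $\theta=\theta_J-x_j^r/r$ is uniform and independent of the past. We use it as the next phase of the chain.

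Magnify by $1/r$ around $x_j^r$. The function $r^{-1}\xi(x_j^r+ry)$ converges to $\na\xi(x_j)\cdot y$ locally in $C^1$. The limiting excursion has finitely many transversal reflections, so it is stable under this perturbation. The point of return therefore converges, and its limit has law $d\gamma$. The chord map is continuous almost everywhere, so $z_{j+1}^r$ converges too.

Consequently $\mathbb E(\phi,\phi\circ\mathsf B_r^j)\to(\phi,\mathsf P^j\phi)$ for continuous $\phi$. By density this holds for all $\phi\in L^2(d\gamma)$.

\emph{Step 4: the chain is ergodic.} If $\mathsf P\phi=\phi$, then $\phi(z_1)=\phi(z_0)$ almost surely. Fix $x$ and any $v$ with $e\cdot v>0$. Place a lattice point at a very small positive height above the plane $e\cdot y=0$. Choose its horizontal position so that the ray hits the vertex of its hyperboloid. This ray is reflected once and leaves the layer before reaching another Voronoi cell.

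Near this configuration, $(v,\theta)\mapsto(v,v')$ is a submersion. So for almost every $x$, the function $\phi(x,\cdot)$ is essentially constant near every $v$. The hemisphere is connected, and therefore $\phi=\phi(x)$. This function takes equal values at the two ends of almost every chord.

By Sard's theorem, every boundary point is the end of a chord transversal at both ends. The ends of such a chord can be moved independently. Thus $\phi$ is locally constant on $\pa\Om$, with equal values at the ends of every such chord.

Assign to $y\in\Om$ the value of $\phi$ at a nearest boundary point. Two nearest points are joined by a transversal chord, so this value is well defined and locally constant in $y$. Since $\Om$ is connected, $\phi$ is constant.

\emph{Step 5: conclusion.} Subtracting a constant, assume that $\psi$ has mean zero over $\Om\times\S^2$. Let $\phi(z)$ be the integral of $\psi$ along the chord of $\Om$ ending at $z$. Then $\int\phi\,d\gamma=0$.

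In $\Om_r$, the function $f=\Pi\psi-\bar\psi$ is invariant and bounded by $2\sup|\psi|$. It induces a $\mathsf B_r$-invariant function on $\gamma_+$. Hence, for every $k$,
\[
e_\psi(\Om_r)^2=\int_{\Om_r\times\S^2}f\psi=C\int f\phi\,d\gamma+O(r)\le C\Big\|\frac1k\sum_{j<k}\phi\circ\mathsf B_r^j\Big\|_{L^2(d\gamma)}+O(r).
\]
By Step 3, the expected square of the last norm tends to $k^{-2}\sum_{i,j<k}(\phi,\mathsf P^{|i-j|}\phi)$ as $r\to0$. By Step 4 and the mean ergodic theorem, this tends to zero as $k\to\infty$. This proves \eqref{goal}.
\end{proof}

\section{The proof of Theorems \ref{th1} and \ref{th2}}\label{end}

\begin{proof}[The proof of Theorem \ref{th1}]
Let $\lambda$ be given by Proposition \ref{smp}. It suffices to find $K$ and $\eps_0$ such that, for $\eps\le\eps_0$ and all the data considered, the solution is global and
\begin{equation}\label{aim}
N(F(t))\le K,\qquad\|F(t)-\mu\|_{l_0,2}\le Ke^{-\lambda\eps t}.
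\end{equation}
Indeed, after decreasing $\eps_0$, Proposition \ref{locp}(ii) and interpolation as in \eqref{int} then give \eqref{decay}.

Suppose that no such $K$ and $\eps_0$ exist. Then there are $\eps_n\to0$ and data for which this statement fails with $K=n$. Let $F_n$ be the corresponding solutions, written as functions of $\tau=\eps_nt$.

Fix $T$ and put
\[
K_T=N(\Gamma)(e^{C_*T}+1)+1.
\]
We claim that, for large $n$, the solution $F_n$ exists on $[0,T]$ with $N(F_n)\le K_T$. Otherwise, along a subsequence, $N(F_n)$ first reaches $K_T$ at times $\tau_n\to\tau_*\le T$. By Proposition \ref{locp}(i), these solutions extend to a fixed interval $[0,\tau_*+c]$, with $N(F_n)\le2K_T$.

Apply Proposition \ref{lim} on this interval. The datum $G(0)$ satisfies \eqref{data}, and it is even in case (c). By \eqref{osc} and \eqref{exp},
\[
K_T=\lim_nN(F_n(\tau_n))\le N(\Gamma)e^{C_*T}+N(\Gamma).
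\]
This is a contradiction, and the claim follows.

A diagonal subsequence now gives a solution $G$ of \eqref{av} on $[0,\infty)$. By Proposition \ref{glob}(i), we may use \eqref{osc} with a function $a$ such that $\int_0^\infty a=\infty$. With the times $\tau_j$ of Proposition \ref{glob}(iii), we obtain
\[
\lim_{j\to\infty}\ \limsup_{n\to\infty}\|F_n(\tau_j)-\mu\|_{l_1,p_1}=0 .
\]
Fix $j$ so that the upper limit is less than $\delta_0$.

The integrals $\int(F_n-\mu)\psi$, for $\psi\in\K$, are conserved. They vanish initially, by \eqref{data} and Lemma \ref{kill}, and in case (c) by evenness. So for large $n$, Proposition \ref{smp} applies from time $\tau_j$ on. Together with the bounds on $[0,\tau_j]$, it shows that $F_n$ is global and satisfies \eqref{aim} with a constant independent of $n$. This contradicts the choice of $F_n$.
\end{proof}

\begin{proof}[The proof of Theorem \ref{th2}]
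The first assertion is Proposition \ref{genp}, and the second follows from Theorem \ref{th1}(a).

For the third, fix $\Gamma$ and an ergodic $\Om\in\D$. Suppose that no neighborhood of $\Om$ admits common constants $K$ and $\eps_0$ in \eqref{aim}. Then the counterexamples $F_n$ above can be taken in containers $\Om_n\to\Om$. This sequence is admissible, so Propositions \ref{locp}, \ref{lim} and \ref{smp} apply to it. The preceding proof gives the same contradiction.

Thus the conclusion of Theorem \ref{th1} holds in a neighborhood of every ergodic container in $\D$. The union of these neighborhoods is open, and it is dense by Proposition \ref{genp}.
\end{proof}

\end{document}
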